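# Near-optimal pseudorandom generators and fully polynomial deterministic counting for polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed degree $d$, we construct an explicit pseudorandom generator for degree-$d$ polynomial threshold functions with seed length
$$O_d\big(\log n+\log(1/\varepsilon)\log\log(1/\varepsilon)\big),$$
over both Gaussian space and the Boolean cube. This is optimal up to the factor $\log\log(1/\varepsilon)$. Previously, no seed length polylogarithmic in $n/\varepsilon$ was known for $d\ge3$ in Gaussian space, or for $d\ge2$ on the cube. We also give a deterministic algorithm that computes the distribution function of a degree-$d$ polynomial to within $\varepsilon$, in either setting, in time polynomial in the input length and $1/\varepsilon$.

## 1. Introduction

How much information is needed to determine the law of a low-degree polynomial in many independent variables? Jones's regularity lemma [J] approximates a degree-$d$ Gaussian polynomial by a polynomial in $M(d,\varepsilon)$ nearly independent, nearly Gaussian variables. Its proof gives no bound on $M$.

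Decompositions of this kind were developed by Kane [K1, K2] and by De and Servedio [DS] to attack two problems about polynomial threshold functions $\mathbf 1[p\ge0]$.

1. **Pseudorandomness.** Construct one small explicit sample space on which every degree-$d$ polynomial has nearly the correct law.
2. **Counting.** Given $p$, approximate $\Pr[p\ge0]$ deterministically.

The size of the decomposition has been the bottleneck in this approach. Kane [K3] identifies it as the obstacle to extending his polylogarithmic Gaussian generator beyond degree two. We avoid the decomposition altogether. For each fixed degree, we solve the first problem up to a $\log\log(1/\varepsilon)$ factor in the seed length, and the second in polynomial time.

### Previous results

A random variable $X$ *$\varepsilon$-fools* $f$ if $\mathbb E f(X)$ is within $\varepsilon$ of the mean of $f$ under the target distribution. The *seed length* is the number of random bits used to sample $X$. For fixed $d$, the nonexplicit optimum is $\Theta(\log(n/\varepsilon))$, provided on the cube that $\varepsilon\ge2^{-n}$. The best explicit bounds were as follows, where $c>0$ is arbitrary.

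| Domain | Degree | Seed length | Source |
|---|---|---|---|
| Cube | $1$ | $O(\log(n/\varepsilon)(\log\log(n/\varepsilon))^2)$ | [GKM] |
| Cube | $2$ | $\varepsilon^{-o(1)}\log n$ | [KR] |
| Cube | $d$ | $O_{d,c}(\varepsilon^{-11-c}\log n)$ | [K1], improving [MZ] |
| Cube | $d$ | $2^{O(\sqrt{d\log n})}+\operatorname{polylog}(1/\varepsilon)$ | [ST] |
| Gaussian | $1$ | $O(\log n+\log(1/\varepsilon)\log\log(1/\varepsilon))$ | [KoM] |
| Gaussian | $2$ | $O(\log^6(1/\varepsilon)\log n\log\log(n/\varepsilon))$ | [K3] |
| Gaussian | $d$ | $O_{d,c}(\varepsilon^{-c}\log n)$ | [K2] |
| Gaussian | $d$ | $(d/\varepsilon)^{O(1)}\log n$ | [KeM, OSTK] |

The recent generators of [CHL+] fool Boolean-valued polynomials over a field. That class does not include general polynomial threshold functions.

For counting on the cube, a fully polynomial deterministic algorithm was known for $d=1$ [GKM+]. For $d=2$, time $\operatorname{poly}(n,2^{\operatorname{poly}(1/\varepsilon)})$ was known [DDS]. For general $d$, De and Servedio [DS] obtained time $O_{d,\varepsilon}(1)\operatorname{poly}(n^d)$, with the overhead coming from their regularity lemma.

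### New results

Logarithms are base two. Let $\Omega(n,b)=(\mathbb F_2^b)^n$ with the uniform distribution. A function $p:\Omega(n,b)\to\mathbb R$ is *$d$-local* if it is a sum of functions that each depend on at most $d$ of the $n$ coordinates. For such $p$, we call $\mathbf 1[p\ge0]$ a *$d$-threshold* and $e^{\mathrm ip}$ a *$d$-phase*. When $b=1$, the $d$-local functions are exactly the real polynomials of degree at most $d$ on $\{0,1\}^n$.

**Theorem 1.** For all $n,b,d\ge1$ and $0<\varepsilon\le1/16$, there is a generator $G:\{0,1\}^s\to\Omega(n,b)$ with
$$s=(2d)^{O(d)}\big(\log n+b+\log(1/\varepsilon)\log\log(1/\varepsilon)\big)$$
that $\varepsilon$-fools every $d$-threshold and every $d$-phase. Each output coordinate is computable in time $\operatorname{poly}(s)$.

**Corollary 2.** Let $n,d\ge1$ and $0<\varepsilon\le1/16$.

**(a) Gaussian space.** There is an explicit random vector $Y\in\mathbb Q^n$, with seed length $(2d)^{O(d)}(\log n+\log(1/\varepsilon)\log\log(1/\varepsilon))$, such that every polynomial $p$ of degree at most $d$ satisfies
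$$\sup_t\big|\Pr[p(Y)\ge t]-\Pr[p(X)\ge t]\big|\le\varepsilon,\qquad X\sim\mathcal N(0,I_n).$$

**(b) All moduli at once.** The generator of Theorem 1 with $b=1$ $\varepsilon$-fools $\mathbf 1[q(x)\equiv a \pmod m]$ for every integer polynomial $q$ of degree at most $d$, every modulus $m$ and every residue $a$.

**(c) Joint laws.** On either domain, all Boolean functions of $r$ degree-$d$ polynomial threshold functions are $\varepsilon$-fooled by an explicit generator with seed length $(2d)^{O(d)}L\log L$, where $L=r\log(nr/\varepsilon)$.

**Theorem 3.** Let $p$ be a rational polynomial of degree at most $d$ in $n$ variables, with description length at most $N$, where $N\ge\max(n,d)$. Let $X$ be uniform on $\{0,1\}^n$ or standard Gaussian. A deterministic algorithm computes $\Pr[p(X)\ge0]$ to additive error $\varepsilon\in(0,1/2)$ in time $(N/\varepsilon)^{2^{O(d)}}$.

For fixed $d$, our seed length is the optimal $O(\log n)$ whenever $\varepsilon\ge n^{-1/\log\log n}$. It improves on [GKM] even for halfspaces. We do not improve every parameter when $d$ grows: [KeM, OSTK] have a better dependence on $d$, and [DS] has a smaller exponent of $n$.

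### Method

The regularity lemma studies flattenings of the coefficient tensor of $p$. We instead study flattenings of the function $e^{\mathrm ip}$. For any split of the variables, the inner product of two rows of the matrix $(e^{\mathrm ip(u,y)})_{u,y}$ is the mean of a $(d-1)$-phase. Hence an $L^2$ error estimate in degree $d$ can be derandomized using degree $d-1$. Both theorems follow from this induction.

Several ingredients come from earlier work.

- Degree reduction by Cauchy–Schwarz, and summing $d$ generators, are familiar from polynomials over finite fields [BV, V].
- The Fourier decomposition in Lemma 5 is that of Forbes and Kelley [FK], in the "bounded independence plus noise" framework of [HLV].
- Passing to phases and repeatedly reducing $n$ to $\sqrt n$ follows the approach of [GKM] in degree one.
- The halving recursion is modeled on Nisan's generator [N].
- The counting algorithm uses a greedy form of Maurey's sampling argument. Compression of weighted sums is also used, for other counting problems, in [YZ].

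## 2. Preliminaries

We write $U$ for a uniform point of the space under discussion. For $a\in\Omega(n,b)$, put
$$\chi_a(x)=(-1)^{\sum_i\langle a_i,x_i\rangle},\qquad \operatorname{supp}a=\{i:a_i\ne0\},\qquad |a|=|\operatorname{supp}a|.$$
Every function has an expansion $f=\sum_a\hat f(a)\chi_a$, and a phase satisfies $\sum_a|\hat f(a)|^2=1$. A vector with $|a|\le k$ is a sum of $k$ vectors with support size at most one. Hence
$$\#\{a:|a|\le k\}\le(n2^b)^k. \tag{1}$$

A random string $Z$ is *$\beta$-biased* if $|\mathbb E\chi_a(Z)|\le\beta$ for every $a\ne0$. This property is preserved by deleting coordinates, by adding an independent string, and by concatenating independent $\beta$-biased strings.

We use five standard facts.

- **(F1)** A $\beta$-biased string of $m$ bits can be generated from $2\lceil\log(m/\beta)\rceil$ bits [AGHP].
- **(F2)** A map $[n]\to[2^r]$ with uniform, $k$-wise independent values can be generated from $O(k(r+\log n))$ bits. In (F1) and (F2), each output is computable in time polynomial in the seed length.
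- **(F3)** Let $k\ge4$ be even, and let $S$ be a sum of $k$-wise independent $[0,1]$-valued variables with $\mathbb ES=\mu$. Then $\Pr[|S-\mu|\ge t]\le8((k\mu+k^2)/t^2)^{k/2}$ [BR].
- **(F4)** Every linear threshold function on $\{\pm1\}^D$ has a representation with integer coefficients of magnitude $2^{O(D\log(2D))}$ [MTT].
- **(F5)** The sum of $m$ independent signs, divided by $\sqrt m$, is within $m^{-1/2}$ of $\mathcal N(0,1)$ in Kolmogorov distance (Berry–Esseen).

For $d\ge1$, let $\mathcal C_d$ be the class of $d$-phases. Let $\mathcal C_0$ consist of the characters multiplied by constants of modulus one. Characters are $1$-phases. So for every $d\ge1$, a character times a $(d-1)$-phase belongs to $\mathcal C_{d-1}$.

**Lemma 4 (degree drop).** Let $p$ be $d$-local with $d\ge1$, and let $u,u'$ be two assignments to the same set $P$ of coordinates. Then $p(u,y)-p(u',y)$ is a $(d-1)$-local function of the remaining coordinates $y$.

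*Proof.* Summands involving no coordinate of $P$ cancel. Every other summand involves at most $d-1$ coordinates outside $P$. ∎

## 3. Sums of noises fool phases

A *hash* is a map $h$ from $[n]$ to a finite totally ordered set. Its fibers are called *buckets*. The *$h$-order* on $[n]$ sorts by $h(i)$ and breaks ties by $i$. For $A\subseteq[n]$ with $|A|\ge k$, let
$$\nu_{h,k}(A)=\text{the number of buckets met by the first $k$ elements of $A$ in the $h$-order.}$$

For $0<\beta\le1$, a random $W\in\Omega(n,b)$ is an *$(h,\beta)$-noise* if its restrictions to the buckets are independent and each is $\beta$-biased.

We measure error uniformly over shifts:
$$\Delta(X;f)=\max_{z\in\Omega(n,b)}|\mathbb Ef(X+z)-\mathbb Ef(U)|.$$

**Lemma 5 (one noise removes one degree).** Let $d,k\ge1$, let $f$ be a $d$-phase, let $h$ be a hash, and let $Q\ge n2^b$. There is a finitely supported distribution $\mathcal D$ on $\mathcal C_{d-1}$, depending only on $f,h,k$, with the following property. If $Z$ is $\eta$-biased and $W$ is an independent $(h,\beta)$-noise, then
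$$\Delta(Z+W;f)\le Q^k\eta+\sqrt n\Big(\sum_{|a|\ge k}\beta^{2\nu_{h,k}(\operatorname{supp}a)-2}|\hat f(a)|^2+Q^{2k}\,\mathbb E_{g\sim\mathcal D}\Delta(Z;g)\Big)^{1/2}.$$

*Proof.* Fix a shift $z$. By (1), the Fourier terms with $0<|a|<k$ contribute at most $Q^k\eta$ to the error. If $k>n$, we are done with any choice of $\mathcal D$. Assume $k\le n$.

**Grouping the remaining terms.** Let $P_i$ be the set of coordinates up to and including $i$ in the $h$-order. Let $\mathcal A_i$ be the set of $\alpha$ with $|\alpha|=k$ whose last nonzero coordinate in this order is $i$.

For an assignment $u$ to $P_i$, let $f^u(x)$ be the value of $f$ after overwriting $x_{P_i}$ by $u$. For $\alpha\in\mathcal A_i$, define
$$f_\alpha=\mathbb E_u[\chi_\alpha(u)f^u],$$
with $u$ uniform. Then $f_\alpha$ does not depend on the coordinates in $P_i$, and
$$\chi_\alpha f_\alpha=\sum_{a:\ a_{P_i}=\alpha_{P_i}}\hat f(a)\chi_a. \tag{2}$$
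Each $a$ with $|a|\ge k$ occurs in (2) for exactly one $\alpha$, obtained by keeping its first $k$ nonzero coordinates. So the functions $\chi_\alpha f_\alpha$ are orthogonal, and their sum is $\sum_{|a|\ge k}\hat f(a)\chi_a$.

**Averaging over the earlier buckets.** Fix $i$. Write $W=W^{<}+W^{\ge}$, where $W^{<}$ agrees with $W$ on the buckets strictly before $h(i)$ and is zero elsewhere. The variables $Z,W^{<},W^{\ge}$ are independent, and $W^{<}$ is supported in $P_i$.

For $\alpha\in\mathcal A_i$, put $\theta_\alpha=\mathbb E\chi_\alpha(W^{<})$. All but one of the buckets met by $\operatorname{supp}\alpha$ precede $h(i)$, so
$$|\theta_\alpha|\le\beta^{\nu_{h,k}(\operatorname{supp}\alpha)-1}. \tag{3}$$
Set
$$H_i=\sum_{\alpha\in\mathcal A_i}\theta_\alpha\chi_\alpha f_\alpha,\qquad V_i=Z+W^{\ge}+z.$$
Averaging over $W^{<}$ gives
$$\mathbb E\sum_{\alpha\in\mathcal A_i}(\chi_\alpha f_\alpha)(Z+W+z)=\mathbb EH_i(V_i).$$
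By Cauchy–Schwarz, the total contribution of the terms with $|a|\ge k$ has absolute value at most
$$\sqrt n\Big(\sum_i\mathbb E|H_i(V_i)|^2\Big)^{1/2}. \tag{4}$$

**Lowering the degree.** Expand
$$|H_i|^2=\sum_{\alpha,\alpha'\in\mathcal A_i}\mathbb E_{u,u'}\big[\theta_\alpha\theta_{\alpha'}\chi_\alpha(u)\chi_{\alpha'}(u')\,g_{\alpha,\alpha',u,u'}\big],$$
where
$$g_{\alpha,\alpha',u,u'}=\chi_{\alpha+\alpha'}\,f^u\,\overline{f^{u'}}.$$
By Lemma 4, each of these functions belongs to $\mathcal C_{d-1}$. Their coefficients have modulus at most one. Since $V_i$ is $Z$ plus an independent shift,
$$\mathbb E|H_i(V_i)|^2\le\mathbb E|H_i(U)|^2+\sum_{\alpha,\alpha'\in\mathcal A_i}\mathbb E_{u,u'}\Delta(Z;g_{\alpha,\alpha',u,u'}). \tag{5}$$
Orthogonality, (2) and (3) give
$$\sum_i\mathbb E|H_i(U)|^2\le\sum_{|a|\ge k}\beta^{2\nu_{h,k}(\operatorname{supp}a)-2}|\hat f(a)|^2.$$

Define $\mathcal D$ by choosing $(\alpha,\alpha')$ uniformly from $\bigcup_i\mathcal A_i^2$, choosing $u,u'$ uniformly, and returning $g_{\alpha,\alpha',u,u'}$. By (1), there are at most $Q^{2k}$ pairs. Summing (5) over $i$ and substituting into (4) proves the lemma. ∎

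We now iterate. The law of each noise is allowed to depend on *all* the hashes. This freedom is needed in Lemma 9.

**Proposition 6.** Let $0<\gamma\le1$ and $Q\ge\max(4,n2^b)$. Let $k\ge4/\gamma$ be an integer, and put
$$k_j=k\lceil12/\gamma\rceil^{d-j},\qquad \eta_j=Q^{-\gamma k_j/4}\qquad(0\le j\le d).$$
Let $h_1,\dots,h_d$ be independent random hashes satisfying
$$\mathbb E\,\beta^{2\nu_{h_j,k_j}(A)-2}\le Q^{-\gamma k_j}\qquad\text{for all $A\subseteq[n]$ with }|A|\ge k_j. \tag{6}$$
Suppose that, conditionally on the hashes, $W_0,\dots,W_d$ are independent, $W_0$ is $\eta_0$-biased, and $W_j$ is an $(h_j,\beta)$-noise for each $j\ge1$. Then $W_0+\dots+W_d$ fools every $d$-phase with error $\eta_d=Q^{-\gamma k/4}$.

*Proof.* For fixed $h_1,\dots,h_j$, let $e_j(f)$ be the supremum of $\Delta(W_0+\dots+W_j;f)$ over all independent families with the stated bias and noise properties. Thus $e_j(f)$ depends only on $f,h_1,\dots,h_j$. We show by induction that
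$$\mathbb E\,e_j(f)\le\eta_j\qquad\text{for every }f\in\mathcal C_j.$$
For $j=0$, this is the definition of bias.

Let $j\ge1$. The sum $Z=W_0+\dots+W_{j-1}$ is $\eta_0$-biased. Apply Lemma 5 with $h_j$ and $k_j$, bound $\Delta(Z;g)$ by $e_{j-1}(g)$, and take the supremum defining $e_j(f)$.

The distribution $\mathcal D$ depends only on $f$ and $h_j$, and $h_j$ is independent of the earlier hashes. So the induction hypothesis gives $\mathbb E\,\mathbb E_{g\sim\mathcal D}e_{j-1}(g)\le\eta_{j-1}$. Jensen's inequality, Parseval's identity and (6) now yield
$$\mathbb E\,e_j(f)\le Q^{k_j}\eta_0+\sqrt n\,\big(\eta_j^4+Q^{2k_j}\eta_{j-1}\big)^{1/2}.$$

We have $\eta_0\le\eta_{j-1}\le Q^{-3k_j}$. Hence $Q^{k_j}\eta_0\le\eta_j^2$ and $Q^{2k_j}\eta_{j-1}\le\eta_j^4$. Also $2n\le Q$ and $\eta_j\le1/Q$. Therefore
$$\mathbb E\,e_j(f)\le(1+\sqrt Q)\eta_j^2\le\eta_j.$$
The case $j=d$ proves the proposition. ∎

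## 4. Reducing the number of coordinates

A *reduction* from a space $\Omega$ to a space $\Omega'$ is a random map $\Phi:\Omega'\to\Omega$ such that, for each realization of $\Phi$, every output coordinate depends on at most one input coordinate. Its *cost* is the number of bits used to sample $\Phi$. It has *error $\delta$* on a class if $\Phi(U)$ $\delta$-fools that class.

If $p$ is $d$-local, then so is $p\circ\Phi$. Reductions therefore compose, both for $d$-phases and for $d$-thresholds, and their costs and errors add. Discarding coordinates, or bits within coordinates, gives a reduction to a larger space with no cost and no error.

In this section, $C$ is a sufficiently large absolute constant.

**Lemma 7 (halving).** Suppose $n$ is even and $b\ge\max(Cd^2,\log n)$. There is a reduction from $\Omega(n,b)$ to $\Omega(n/2,b)$ with cost $(2d)^{O(d)}b$ and error $2^{-b}$ on $d$-phases.

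*Proof.* In Proposition 6, take
$$h_j(i)=\lceil i/2\rceil,\qquad \beta=2^{-b/(4d)},\qquad Q=2^{2b},\qquad \gamma=\frac1{16d},\qquad k=64d.$$
Any $k_j$ coordinates meet at least $k_j/2$ buckets. So the left side of (6) is at most $\beta^{k_j-2}\le\beta^{k_j/2}=Q^{-\gamma k_j}$.

By (F1) and $b\ge Cd^2$, a $\beta$-biased string of $2b$ bits has seed length at most $b/(2d)+2\log b+4\le b/d$. An input coordinate therefore holds $d$ such seeds. Use the $j$th seed in input coordinate $c$ to generate $W_j$ on the pair $\{2c-1,2c\}$.

The randomness of $\Phi$ is an $\eta_0$-biased string $W_0$, and its output is $W_0+\dots+W_d$. On uniform input, Proposition 6 gives error $Q^{-1}\le2^{-b}$. The cost is $O(\log(nb)+\gamma k_0b)=O((192d)^db)$. ∎

Halving alone would take $\log n$ rounds. To go faster, we need a hash with few buckets that spreads out the first $k$ elements of any set, however large. We obtain it by placing sparse buckets before dense ones.

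**Lemma 8 (spreading hash).** Let $n=2^\lambda$, let $v\ge2^{12}$ be a power of two, and let $k$ be even with $4\le k\le v$. There is a random hash with range size $(\lambda+1)v^6$ and seed length $O(k(\lambda+\log v))$ such that
$$\Pr[\nu_{h,k}(A)\le k/2]\le v^{-k/4}\qquad\text{whenever }|A|\ge k.$$

*Proof.* Using (F2), choose independent maps $\rho:[n]\to[n]$ and $c:[n]\to[v^6]$, each with uniform $k$-wise independent values. Call $\ell(i)=\lceil\log\rho(i)\rceil$ the level of $i$, and $c(i)$ its color. Set $h(i)=(\ell(i),c(i))$, ordered lexicographically. For $0\le\ell\le\lambda$, we have $\Pr[\ell(i)\le\ell]=2^\ell/n$.

If $|A|<v^2$, put $\ell_*=\lambda$. Otherwise, let $\ell_*$ be the least level with $|A|2^{\ell_*}/n\ge v^2$. Let
$$B=\{i\in A:\ell(i)\le\ell_*\},\qquad \mu=\mathbb E|B|.$$
In both cases $\mu\le2v^2$. In the first case $B=A$, so $|B|\ge k$. In the second, $\mu\ge v^2$, and (F3) gives
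$$\Pr[|B|<k]\le\Pr\big[\,\big||B|-\mu\big|\ge\mu/2\,\big]\le8(8k/\mu)^{k/2}\le8(8/v)^{k/2}.$$

If $|B|\ge k$, then the first $k$ elements of $A$ lie in $B$. If they meet at most $k/2$ buckets, they use at most $k/2$ colors. The expected number of $k$-subsets of $B$ is at most $\mu^k/k!\le(2ev^2/k)^k$. A fixed $k$-set uses at most $k/2$ colors with probability at most
$$(v^6)^{k/2}\Big(\frac{k}{2v^6}\Big)^k=\Big(\frac k{2v^3}\Big)^k.$$
Colors are independent of levels. The total failure probability is therefore at most
$$8(8/v)^{k/2}+(e/v)^k\le9(8/v)^{k/2}\le v^{-k/4}.\qquad∎$$

For $\lambda$ a power of two, write $\Omega_\lambda=\Omega(2^\lambda,16d\lambda)$.

**Lemma 9 (square root).** Suppose $0<\delta\le1/16$ and $\lambda\ge Cd^3\log\log(1/\delta)$. There is a reduction from $\Omega_\lambda$ to $\Omega_{\lambda/2}$ with cost $(2d)^{O(d)}(\lambda+\log(1/\delta))$ and error $\delta$ on $d$-phases.

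*Proof.* **Parameters.** Put
$$n=2^\lambda,\qquad b=16d\lambda,\qquad Q=2^{17d\lambda},\qquad v=2^{\lfloor\lambda/(14d)\rfloor},\qquad\beta=1/v.$$
Define $\gamma$ by $Q^\gamma=v^{1/8}$. Since $\log v\ge\lambda/(28d)$, we have $1/(4000d^2)\le\gamma\le1$.

Let $k$ be the least even integer that is at least $\max(4/\gamma,\,32\log(1/\delta)/\log v)$, and define $k_j,\eta_j$ as in Proposition 6. Then
$$\eta_d=v^{-k/32}\le\delta,\qquad k_0\le(2d)^{O(d)}\big(1+\log(1/\delta)/\lambda\big).$$
In particular, $\log k_0\le O(d\log(2d))+\log\log(1/\delta)$. For large $C$, the hypothesis on $\lambda$ ensures that $v\ge\max(2^{12},k_0,\lambda+1)$ and $b\le n$.

Choose $h_1,\dots,h_d$ independently by Lemma 8, using the parameter $k_j$ for $h_j$. Then (6) holds, because its left side is at most
$$v^{-k_j/4}+\beta^{k_j}\le v^{-k_j/8}=Q^{-\gamma k_j}.$$

**The reduction.** Define the *cell* of $i$ to be $\pi(i)=(h_1(i),\dots,h_d(i))$. There are at most $v^{7d}\le2^{\lambda/2}$ possible cells, so we may identify them with coordinates of $\Omega_{\lambda/2}$.

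Let $\Gamma$ be a $\beta$-biased generator with values in $\Omega(n,b)$. By (F1), its seed length is $2\lceil\log(nbv)\rceil\le6\lambda$. Each coordinate $y_c$ of $y\in\Omega_{\lambda/2}$ has $8d\lambda$ bits, so it holds $d$ seeds $y_{c,1},\dots,y_{c,d}$.

The randomness of $\Phi$ consists of the hashes and an independent $\eta_0$-biased string $W_0$. Set
$$\Phi(y)=W_0+W_1+\dots+W_d,\qquad (W_j)_i=\Gamma(y_{\pi(i),j})_i.$$
Output coordinate $i$ depends only on input coordinate $\pi(i)$, so this is a reduction.

**Error and cost.** Condition on the hashes and take $y$ uniform. The strings $W_0,\dots,W_d$ are independent. For $j\ge1$, the restrictions of $W_j$ to the cells are independent and $\beta$-biased. Every $h_j$-bucket is a union of cells, so $W_j$ is an $(h_j,\beta)$-noise. Proposition 6 gives error at most $\delta$.

Sampling $W_0$ and the hashes costs $O(dk_0\lambda)$ bits, which is within the stated bound. ∎

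## 5. The generator

**Lemma 10.** Every $d$-threshold on $\Omega(n,b)$ is a linear combination of $d$-phases whose coefficients have total absolute value $O((n2^b)^{2d})$.

*Proof.* A $d$-local function is a linear combination of the $D\le(n2^b)^d$ characters with $|a|\le d$. Apply (F4), treating these characters as variables. The threshold then equals $\mathbf 1[q\ge0]$ for an integer-valued $d$-local $q$ with $|q|<R$, where $R$ is an integer and $\log R=O(D\log(2D))$.

Now $q\ge0$ exactly when $q\bmod2R$ lies in $\{0,\dots,R-1\}$. Expanding the indicator of this interval on $\mathbb Z/2R\mathbb Z$ gives
$$\mathbf 1[q\ge0]=\sum_{-R<\xi\le R}c_\xi\, e^{\mathrm i\pi\xi q/R}.$$
Here $c_0=1/2$, and summing a geometric series gives $|c_\xi|\le1/(2|\xi|)$ for $\xi\ne0$. Hence $\sum_\xi|c_\xi|=O(1+\log R)=O(D^2)$. ∎

### Proof of Theorem 1

Put $L=\log(1/\varepsilon)\ge4$. On $\Omega_\lambda$, the bound in Lemma 10 is at most $2^{C_1d^2\lambda}$ for an absolute constant $C_1$. Define
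$$\delta_\lambda=\varepsilon\,2^{-(C_1d^2+1)\lambda}.$$
A distribution that $\delta_\lambda$-fools $d$-phases on $\Omega_\lambda$ then fools both $d$-phases and $d$-thresholds with error $\varepsilon2^{-\lambda}$.

Let $\lambda_*$ be the least power of two that is at least $C_2d^4\log L$, where $C_2$ is a large absolute constant. For every $\lambda\ge\lambda_*$,
$$Cd^3\log\log(1/\delta_\lambda)\le Cd^3(\log L+3\log\lambda)\le\lambda.$$
The last inequality uses $d^3\le(\lambda/C_2)^{3/4}$. Thus Lemma 9 applies with error $\delta_\lambda$.

**First stage.** Let $\lambda_0$ be the least power of two that is at least $\max(\log n,b,\lambda_*)$. Reduce $\Omega(n,b)$ to $\Omega_{\lambda_0}$ at no cost. Then apply Lemma 9 for $\lambda=\lambda_0,\lambda_0/2,\dots,2\lambda_*$, reaching $\Omega_{\lambda_*}$. If $\lambda_0=\lambda_*$, this stage is empty.

The step at $\lambda$ costs $(2d)^{O(d)}(\lambda+L)$. The values of $\lambda$ sum to at most $2\lambda_0$, and at most $1+\log L$ of them are less than $L$. The total cost is therefore
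$$(2d)^{O(d)}(\lambda_0+L\log L).$$

**Second stage.** Enlarge each coordinate of $\Omega_{\lambda_*}$ to
$$b_*=16d\lambda_*+\lceil\log(\lambda_*/\delta_{\lambda_*})\rceil$$
bits. Apply Lemma 7 exactly $\lambda_*$ times, and choose the single remaining coordinate uniformly.

The resulting distribution on $\Omega_{\lambda_*}$ fools $d$-phases with error $\lambda_*2^{-b_*}\le\delta_{\lambda_*}$. It therefore fools both classes with error $\varepsilon2^{-\lambda_*}$. Its seed length is $(2d)^{O(d)}\lambda_*b_*=(2d)^{O(d)}L\log L$.

**Conclusion.** For either class, the total error is at most $\varepsilon\sum_{\lambda\ge\lambda_*}2^{-\lambda}\le\varepsilon$. Since $\lambda_0=O(\log n+b+d^4\log L)$, the seed length is as claimed.

To compute one output coordinate, follow the single coordinate on which it depends through the successive reductions. Each reduction needs $O(d)$ evaluations of hashes and of coordinates of small-bias strings. This takes time $\operatorname{poly}(s)$. ∎

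### Passing to Gaussian space

Define $S:\{0,1\}^{nm}\to\mathbb R^n$ by
$$S(x)_i=m^{-1/2}\sum_{j=1}^m(1-2x_{ij}).$$
This map is affine, so composing with it does not increase degree. Its coefficients are rational when $m$ is a perfect square.

**Lemma 11.** Let $F:\mathbb R^n\to\{0,1\}$ be a function of $r$ polynomial threshold functions of degree at most $d$. For standard Gaussian $X$,
$$|\mathbb EF(S(U))-\mathbb EF(X)|\le6nrd/\sqrt m.$$

*Proof.* Fix all coordinates but one. The restricted polynomials that are not identically zero have at most $rd$ roots in total. These split the line into at most $2rd+1$ points and open intervals, on each of which $F$ is constant. By (F5), replacing the free coordinate by a Gaussian changes the probability of each piece by at most $2/\sqrt m$. Replace the $n$ coordinates one at a time. ∎

### Proof of Corollary 2

Let $m$ be the least perfect square that is at least $(12nrd/\varepsilon)^2$, so that the error in Lemma 11 is at most $\varepsilon/2$.

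For (a), take $r=1$. Apply $S$ to the generator of Theorem 1 on $nm$ bits with error $\varepsilon/2$.

For (b), the indicator equals $m^{-1}\sum_{j=0}^{m-1}e^{2\pi\mathrm ij(q-a)/m}$, where $m$ now denotes the modulus. This is an average of $d$-phases.

For (c), consider the cube first, and let $w$ be the bound in Lemma 10. A Boolean function of thresholds $t_1,\dots,t_r$ is a sum of distinct products $\prod_jt'_j$, with $t'_j\in\{t_j,1-t_j\}$. Products of $d$-phases are $d$-phases. So the function is a combination of $d$-phases of total weight at most $(2w+1)^r$. Use Theorem 1 with error $\varepsilon/(2(2w+1)^r)$. For Gaussian space, do the same on the domain of $S$ and apply Lemma 11. ∎

## 6. Deterministic counting

Let $\mu$ be a probability measure on $\mathbb R$, with characteristic function $\kappa(t)=\int e^{\mathrm i\xi t}\,d\mu(\xi)$. We first show how to estimate $\mathbb E\kappa(q(U))$. We then choose $\mu$ so that this quantity determines the mean sign of $q$.

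**Proposition 12.** Let $q$ be an integer multilinear polynomial of degree at most $d$ on $\{0,1\}^n$. Let $0<\delta<1$ and $K=9n^2/\delta$. Given access to approximations of $\kappa$, one can deterministically compute $\mathbb E\kappa(q(U))$ to within $\delta$ in time $K^{O(2^d)}$ times a polynomial in the description length of $q$. The algorithm queries $\kappa$ only at integers, and accuracy $K^{-O(2^d)}$ suffices.

*Proof.* We use recursion on $d$. If $d=0$, evaluate $\kappa$ once. Otherwise, put $M=\lceil8n^2/\delta^2\rceil$. We grow $M$ strings one bit at a time, starting with $M$ empty strings.

**Inner products.** For $u\in\{0,1\}^i$, define a unit vector in $L^2(\mu\times\text{uniform measure on }\{0,1\}^{n-i})$ by
$$v_u(\xi,y)=e^{\mathrm i\xi q(u,y)}.$$
For strings $u,u'$ of the same length,
$$\langle v_u,1\rangle=\mathbb E_y\kappa(q(u,y)),\qquad\langle v_u,v_{u'}\rangle=\mathbb E_y\kappa\big(q(u,y)-q(u',y)\big).$$
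By Lemma 4, the second quantity is an instance of the same problem in degree $d-1$.

**One round.** Suppose the current strings $u_1,\dots,u_M$ have length $i-1$. Put
$$w_j=\tfrac12(v_{u_j0}-v_{u_j1}),$$
so that $\|w_j\|\le1$. Estimate each $\langle w_l,w_j\rangle$ to within $1/M$, using four recursive calls of accuracy $1/M$.

Choose signs $\sigma_1,\dots,\sigma_M$ in order. Pick $\sigma_j$ so that the resulting estimate of
$$\sigma_j\operatorname{Re}\Big\langle\sum_{l<j}\sigma_lw_l,\;w_j\Big\rangle$$
is nonpositive. Its true value is then at most $(j-1)/M$. Consequently,
$$\Big\|\sum_j\sigma_jw_j\Big\|^2\le\sum_{j=1}^M\Big(1+\frac{2(j-1)}M\Big)\le2M. \tag{7}$$
Append $0$ to $u_j$ if $\sigma_j=1$, and append $1$ otherwise.

**Error.** Let $m_i=M^{-1}\sum_j\mathbb E_y\kappa(q(u_j,y))$, evaluated when the strings have length $i$. Then $m_0=\mathbb E\kappa(q(U))$. Since $\langle v_u,1\rangle=\frac12\langle v_{u0}+v_{u1},1\rangle$, inequality (7) gives
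$$|m_i-m_{i-1}|=\frac1M\Big|\Big\langle\sum_j\sigma_jw_j,1\Big\rangle\Big|\le\sqrt{2/M}\le\frac\delta{2n}.$$
So $m_n=M^{-1}\sum_j\kappa(q(u_j))$ is within $\delta/2$ of $m_0$. Evaluate it to within $\delta/2$.

**Running time.** Keep $n$ as an upper bound on the number of variables throughout the recursion. A call with parameter $K$ makes at most $4nM^2\le K^5$ recursive calls. Each has parameter $9n^2M\le K^2$. The recursion has depth $d$, so there are $K^{O(2^d)}$ calls in total. The sum of the absolute values of the coefficients at most doubles at each level. This gives the stated bit complexity. ∎

### Proof of Theorem 3

First consider the cube. Make $p$ multilinear, clear denominators by a positive multiplier, and put $q=2p+1$. Then
$$\Pr[p(U)\ge0]=\tfrac12\big(1+\mathbb E\operatorname{sgn}q(U)\big).$$
Moreover $1\le|q|\le R$, where $R$ is the sum of the absolute values of the coefficients of $q$. We have $\log R\le\operatorname{poly}(N)$.

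Set $\tau=\varepsilon/4$, $T=R/\tau$ and $\Lambda=\ln(T/\tau)$. Define
$$d\mu(\xi)=\frac{e^{-\tau\xi}-e^{-T\xi}}{\Lambda\xi}\,d\xi\qquad(\xi>0).$$
By Frullani's integral, $\mu$ is a probability measure and
$$\kappa(t)=\frac{\operatorname{Log}(T-\mathrm it)-\operatorname{Log}(\tau-\mathrm it)}{\Lambda},$$
where $\operatorname{Log}$ is the principal natural logarithm. This expression can be evaluated to any requested precision in polynomial time. Taking imaginary parts gives
$$\frac{2\Lambda}\pi\operatorname{Im}\kappa(t)=\frac2\pi\Big(\arctan\frac t\tau-\arctan\frac tT\Big).$$
For $1\le|t|\le R$, the right side differs from $\operatorname{sgn}t$ by at most $\tau/|t|+|t|/T\le\varepsilon/2$.

Apply Proposition 12 with a rational $\delta\in[\varepsilon/(2\Lambda),\varepsilon/\Lambda]$. This determines $\mathbb E\operatorname{sgn}q(U)$ to within $3\varepsilon/2$, and hence the desired probability to within $\varepsilon$. The running time is $(N/\varepsilon)^{O(2^d)}$.

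For Gaussian inputs, use Lemma 11 with $r=1$ and error $\varepsilon/2$. The polynomial $p\circ S$ has degree at most $d$ and can be written down in time $(N/\varepsilon)^{O(d)}$. Apply the cube algorithm to it with error $\varepsilon/2$. ∎
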